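# Uniqueness of tangent flows for symplectic and zero-Maslov Lagrangian mean curvature flow of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Li showed that blow-ups of a symplectic mean curvature flow at its first singular time subconverge to unions of planes. We prove that the full family of blow-ups converges, with a rate. No assumption is made on the multiplicities of the planes or on how they intersect. The same holds for zero-Maslov Lagrangian surfaces and for blow-downs of ancient solutions. The main tool is a logarithmic Łojasiewicz inequality for the distance from the Gaussian area to the integers.

## 1. Introduction

Let $\Sigma_t$, $0\le t<T<\infty$, be a smooth mean curvature flow of closed oriented immersed surfaces in $M$. We consider two settings.

* **(S)** $M$ is a compact Kähler–Einstein surface and $\Sigma_0$ is symplectic, that is, its Kähler angle satisfies $\cos\alpha>0$.
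* **(L)** $M$ is a compact Calabi–Yau surface or $\mathbb C^2$, and $\Sigma_0$ is Lagrangian with zero Maslov class.

### Known results

In setting (S) there are no Type I singularities [CL1, Wa]. The main theorem of Chen and Li [CL2] states that each tangent cone at a singular point $(x_0,T)$ is a finite union of more than one plane, complex for a complex structure on $\mathbb R^4$. These cones are subsequential limits and could depend on the sequence of scales. For zero-Maslov Lagrangians, Neves [N] proved that tangent flows are unions of special Lagrangian cones, whose set of angles is independent of the sequence.

To my knowledge, uniqueness of the planes themselves was known only for Lagrangian flows, in the following cases.

* Lotay, Schulze and Székelyhidi [LSS] treat rational zero-Maslov flows with a tangent flow consisting of two transverse planes of multiplicity one.
* Li and Székelyhidi [LS, Theorem 8] treat exact flows in $\mathbb C^2$ with a tangent flow that is a multiplicity-one special Lagrangian union of pairwise transverse planes.
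* Chang, Qiu and Zhang [CQZ] treat rational flows with two transverse multiplicity-one planes of distinct angles. In that case the curvature stays bounded.

The uniqueness theorems in [Sc, CM, CS, LZ, FH, O] concern other multiplicity-one models and do not apply to unions of planes in $\mathbb R^4$.

### New results

Fix $x_0\in M$ and normal coordinates centred at $x_0$. Put $\tau=-\log(T-t)$, and let $\mu_\tau$ be the area measure of $N_\tau=e^{\tau/2}\Sigma_t$.

**Theorem 1.** *Assume (S) or (L).*

**(a)** *There are finitely many planes $P_j$ through the origin and positive integers $m_j$ such that $\mu=\sum_j m_j\mathcal H^2\llcorner P_j$ satisfies*
$$|\mu_\tau(f)-\mu(f)|\le \frac{C_R\|f\|_{C^1}}{\log\tau}$$
*for every $R$, all $f\in C^1_c(B_R)$ and all large $\tau$. In particular the tangent flow at $(x_0,T)$ is unique.*

**(b)** *In case (S), suppose the $P_j$ are complex lines for one orthogonal complex structure inducing the orientation of $M$. Then $1/\log\tau$ can be replaced by $e^{-c\sqrt\tau}$ for some $c>0$.*

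**(c)** *In case (S), the final time slice $\lim_{t\to T}\Sigma_t$ has a unique tangent cone at $x_0$, both as a measure and as a current. This cone is $\sum_jm_jP_j$.*

Thus all the "$\lambda$ tangent cones" and "$t$ tangent cones" of [CL2] at a point coincide. The integer $\sum m_j\ge0$ is the Gaussian density. At a singular point it is at least $2$, by White's regularity theorem [Wh2]. In case (L), part (a) removes the hypotheses of multiplicity one, transversality, and exactness or rationality from the uniqueness results above.

The proof is independent of [CL2]. The argument there for a common complex structure joins points of the rescaled surface inside a fixed ball, so it relies on local connectedness (compare Theorems A and B of [N]). I neither use nor reprove that assertion, which is why it appears as the hypothesis of (b).

**Theorem 2.** *Let $\Sigma_t\subset\mathbb C^2$, $t<0$, be a smooth ancient mean curvature flow of oriented surfaces, properly immersed in space-time, with uniformly bounded area ratios. Suppose that $\cos\alpha\ge\delta>0$, or that the $\Sigma_t$ are Lagrangian with uniformly bounded real-valued angle. Then (a) holds for $N_\tau=\Sigma_t/\sqrt{-t}$ as $\tau=\log(-t)\to\infty$, so the blow-down is unique. When $\cos\alpha\ge\delta$, (b) holds as well.*

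Both theorems follow from an inequality for a single surface, Theorem 3 below. The passage from such an inequality to convergence follows the scheme of Łojasiewicz, Simon [Si1] and Kurdyka [K].

## 2. The inequality

Let $I_1,I_2,I_3=I_1I_2$ be the standard quaternionic structures on $\mathbb R^4$. For $e\in\mathbb R^3$ put $I_e=\sum e_iI_i$ and $\omega_e(X,Y)=\langle I_eX,Y\rangle$. Then $I_eI_f=-\langle e,f\rangle+I_{e\times f}$. The standard Kähler form is $\omega_1$.

Let $\Sigma$ be a smooth oriented surface without boundary, properly immersed in an open ball $B_{R_*}$ centred at the origin. Lengths, areas and components are always taken on the abstract surface. Let $j$ be rotation by $90^\circ$ in $T\Sigma$. The Gauss map $J:\Sigma\to S^2$ is defined by $I_J|_{T\Sigma}=j$. With $J_e=\langle J,e\rangle$ we have $\omega_e|_\Sigma=J_e\,d\mu$, so $J_1=\cos\alpha$.

Write $r=|x|$ and $\Sigma(t)=\Sigma\cap\{r<t\}$, and set
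$$\rho=\frac1{4\pi}e^{-r^2/4},\qquad F=\int_\Sigma\rho,\qquad \phi=H+\tfrac12x^\perp,\qquad \|f\|^2=\int_\Sigma|f|^2\rho .$$
Norms written $\|\cdot\|_{L^p}$ are unweighted.

**Definition.** Let $\Lambda\ge1$. An *angle function* is a smooth function $\theta:\Sigma\to[-\Lambda,\Lambda]$ such that
$$J_a+iJ_b=qe^{i\theta},\qquad q\ge1/\Lambda,$$
for some fixed orthonormal pair $a,b\in\mathbb R^3$. The surface is *$\Lambda$-tame* if $|\Sigma(t)|\le\Lambda t^2$ for all $t>0$ and there are angle functions $\theta_1,\theta_2$ with
$$|\nabla J|\le\Lambda(|\nabla\theta_1|+|\nabla\theta_2|).$$

Every angle function satisfies $|\nabla\theta|\le\Lambda|\nabla J|$. Given the area bound, there are two basic examples.

* If $J_1\ge\delta>0$, take $\theta_i=\arctan(J_{i+1}/J_1)$. These are bi-Lipschitz coordinates on the cap $\{J_1\ge\delta\}\subset S^2$.
* If $\Sigma$ is Lagrangian with bounded angle $\theta$, then $J=(0,\cos\theta,\sin\theta)$. Take $\theta_1=\theta_2=\theta$.

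In Sections 2–4, the constants $C,c>0$ depend only on $\Lambda$. Put
$$E=\sum_{i=1}^2\min_{s\in\mathbb R}\|\theta_i-s\|\le C.$$

**Theorem 3.** *Let $\Sigma$ be $\Lambda$-tame in $B_{R_*}$ with $R_*\ge9$, and suppose $\max(\|\phi\|,e^{-R_*})\le\sigma\le\frac12$. Then for every $R\ge2$,*
$$\operatorname{dist}(F,\mathbb Z)\le C\Big(e^{R^2}\sigma^2\log\frac1\sigma+\frac{\sigma E}{R^4}\Big).\tag{1}$$
*In particular,*
$$\operatorname{dist}(F,\mathbb Z)\le \frac{C\sigma}{\log^2(1/\sigma)}.\tag{2}$$

No bound on curvature or genus is assumed. The order of (2) is optimal for tame surfaces, as shown at the end of Section 4. I do not claim that the rates in Theorem 1 are optimal.

We begin with three facts about the Gauss map. The third is what allows necks to be handled without describing their shape.

**Lemma 4.** *Let $\theta$ be an angle function.*

(i) $|H|\le\sqrt2|\nabla J|$, *and hence* $|x^\perp|\le2|\phi|+3|\nabla J|$.

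(ii) *For every compactly supported Lipschitz function $\psi$ on $\Sigma$,*
$$\Big|\int\rho q^2\langle\nabla\theta,\nabla\psi\rangle\Big|\le2\int\rho|\phi|\Big(|\nabla\psi|+|\psi|(|\nabla J|+r)\Big).$$

(iii) *If $\gamma$ is a compact component of a regular level set of $\theta$, then $\int_\gamma q|\nabla\theta|\le\int_\gamma|H|$.*

*Proof.* Differentiating $I_JY=jY$ gives $I_{dJ(X)}Y=A(X,jY)-I_JA(X,Y)$. For a unit tangent vector $X$ it follows that
$$H=I_{dJ(jX)}X+I_JI_{dJ(X)}X=I_{dJ(jX)+J\times dJ(X)}X .$$
This proves (i). It also gives, for every tangent vector $X$,
$$\omega_e(X,H)=dJ_e(jX)+\langle e,J\times dJ(X)\rangle.\tag{3}$$

(ii) Define $\mathbb R^3$-valued one-forms on $\Sigma$ by $\beta_e(X)=\omega_e(X,\phi)$ and $\lambda_e(X)=\omega_e(x,X)$. By (3),
$$\beta=dJ\circ j+J\times dJ-\tfrac12\lambda-\tfrac12J\,\langle j\,\cdot\,,x\rangle .$$
We have $d\lambda=2J\,d\mu$, and $d(J\times dJ)$ is parallel to $J$. Also $d(\xi\circ j)=-(\operatorname{div}\xi)\,d\mu$ for any one-form $\xi$. So, with $\mathcal L=\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)$,
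$$d\beta=(-\mathcal LJ+wJ)\,d\mu$$
for some scalar function $w$. Since $q^2\nabla\theta=J_a\nabla J_b-J_b\nabla J_a$, we obtain
$$\operatorname{div}(\rho q^2\nabla\theta)\,d\mu=\rho\,(J_b\,d\beta_a-J_a\,d\beta_b).$$
Multiply by $\psi$, integrate both sides by parts, and use $|\beta_a|,|\beta_b|\le|\phi|$.

(iii) Let $\theta=s$ on $\gamma$. Put $f=a\cos s+b\sin s$ and $e=-a\sin s+b\cos s$, so that $J_e=q\sin(\theta-s)$. On $\gamma$ we have $J_e=0$ and $J_f=q>0$. Hence
$$J=f\cos\vartheta+(e\times f)\sin\vartheta$$
for a single-valued function $\vartheta:\gamma\to(-\frac\pi2,\frac\pi2)$. Let $X$ be the unit tangent of $\gamma$ with $jX=\nabla\theta/|\nabla\theta|$. Then (3) reads
$$\omega_e(X,H)=q|\nabla\theta|+d\vartheta(X).$$
Integrate over $\gamma$. ∎

## 3. Estimates for the Gauss map

Let $\Sigma$ be $\Lambda$-tame in $B_{R_*}$ with $R_*\ge9$, and let $\sigma\ge\max(\|\phi\|,e^{-R_*})$. Fix a smooth cutoff $\zeta=\zeta_0(r-R_*)$ with values in $[0,1]$, equal to $1$ for $r\le R_*-2$ and to $0$ for $r\ge R_*-1$. The area bound gives
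$$\int_{r\ge R_*-2}\rho\le Ce^{-4R_*},\qquad\text{so}\qquad\|\nabla\zeta\|\le C\sigma.\tag{4}$$
Put
$$\epsilon^2=\|\zeta\nabla J\|^2+\|\zeta x^\perp\|^2 .$$

**Lemma 5.**

(i) *If $f$ is smooth and $|f|\le2\Lambda$, then $\|\zeta rf\|\le C(\|f\|+\|\zeta\nabla f\|+\sigma)$.*

(ii) $\epsilon^2\le C\sigma(\sigma+E)$. *In particular $\epsilon^2\le C\sigma$ if $\sigma\le\frac12$.*

(iii) *Let $\sigma\le\frac12$, let $\theta$ be an angle function, and let $S$ be a finite union of bounded intervals. Then*
$$\int_{\theta\in S}\zeta^2\rho|\nabla\theta|^2\le C\sigma(\sigma+|S|).$$

*Proof.* (i) Put $g=\zeta f$. Since $\operatorname{div}x^T=2+\langle H,x\rangle$,
$$\operatorname{div}(\rho g^2x^T)=\rho\Big(2g\langle\nabla g,x\rangle+g^2\big(2+\langle\phi,x\rangle-\tfrac12r^2\big)\Big).$$
Integration gives $\frac12\|rg\|^2\le\|rg\|(2\|\nabla g\|+\|g\phi\|)+2\|g\|^2$, and (i) follows.

(ii) Let $s_i$ be the Gaussian mean of $\theta_i$, and use $\psi=\zeta^2(\theta_i-s_i)$ in Lemma 4(ii). By (4) and (i),
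$$\|\zeta\nabla\theta_i\|^2\le C\sigma\big(\|\zeta\nabla J\|+\sigma+\|\theta_i-s_i\|\big).$$
Sum over $i$, use tameness, and absorb the term containing $\|\zeta\nabla J\|$. Lemma 4(i) then bounds $\|\zeta x^\perp\|$.

(iii) Use $\psi=\zeta^2k(\theta)$, where $k(s)=|S\cap(-\infty,s]|\le|S|$. Denote the integral in (iii) by $G^2$. Since $\epsilon\le C$ and $\|r\|\le C$, we get $G^2\le C\sigma G+C\sigma|S|$. ∎

The bound $\epsilon^2\le C\sigma$ alone is just too weak to give uniqueness. We improve it on balls of moderate radius. The first step is to show that a function of small energy is close to finitely many constants. This combines a Poincaré inequality with several medians, an idea due to Menne [Me], with an estimate of Trudinger type [T].

**Lemma 6.** *Let $R+3<R_*$. Suppose $\|f\|_{L^2}\le C_0\|\nabla f\|_{L^1}$ for all Lipschitz $f$ with compact support in $\Sigma(R+3)$. Let $\theta$ be smooth on $\Sigma$, and put $d=\|\nabla\theta\|_{L^2(\Sigma(R+3))}$. Then there is a nonempty set $Z\subset\mathbb R$ with $\#Z\le1+25C_0^2|\Sigma(R+3)|$ such that, for all integers $n\ge1$,*
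$$\big|\Sigma(R+1)\cap\{\operatorname{dist}(\theta,Z)>4C_0\sqrt n\,d\}\big|\le4^{-n}|\Sigma(R+2)|.$$

*Proof.* Put $c_0=(5C_0)^{-2}$. Using quantiles of $\theta$, choose $Z$ of the stated size so that $|\Sigma(R+3)\cap\{\theta\in I\}|\le c_0$ for each component $I$ of $\mathbb R\setminus Z$.

Fix $I$ and set $f=\operatorname{dist}(\theta,Z)1_I(\theta)$. For $s>0$ let $l(s)$ be the length of $\{f=s\}\cap\Sigma(R+3)$, and let $v(t)=|\{f>s\}\cap\Sigma(t)|$. Apply the Sobolev inequality to Lipschitz approximations of the indicator function of $\{f>s\}\cap\Sigma(t)$. For almost every $s$ this gives
$$v(t)^{1/2}\le C_0\big(l(s)+v'(t)\big)\qquad\text{for a.e. }t<R+3.$$
If $v(R+2)^{1/2}>2C_0l(s)$, then $(v^{1/2})'\ge1/(4C_0)$ almost everywhere on $(R+2,R+3)$. This contradicts $v\le c_0$. Hence $v(R+2)^{1/2}\le2C_0l(s)$.

Integrate in $s$. By Minkowski's inequality, the coarea formula and Cauchy–Schwarz,
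$$\|f\|_{L^2(\Sigma(R+2))}\le2C_0\|\nabla f\|_{L^1(\Sigma(R+3))}\le\|\nabla f\|_{L^2(\Sigma(R+3))}.$$
Squaring and summing over $I$ gives $\|\operatorname{dist}(\theta,Z)\|_{L^2(\Sigma(R+2))}\le d$. Therefore
$$g=\min\big(1,(R+2-r)_+\big)\operatorname{dist}(\theta,Z)$$
satisfies $\|\nabla g\|_{L^2}\le2d$. If $d=0$, then $g=0$ and we are done.

Otherwise put $h=4C_0d/\sqrt n$, $g_k=\min((g-kh)_+,h)$ and $v_k=|\{g>kh\}|$. The Sobolev inequality for $g_k$ gives
$$h^2v_{k+1}\le C_0^2v_k\|\nabla g_k\|_{L^2}^2.$$
Since $\sum_k\|\nabla g_k\|^2_{L^2}\le4d^2$, the arithmetic–geometric mean inequality yields
$$v_n\le v_0\Big(\frac{4C_0^2d^2}{nh^2}\Big)^n=4^{-n}v_0.\qquad∎$$

**Proposition 7.** *There is $c_1\in(0,1)$ with the following property. Let $\sigma\le\frac12$ and $R\ge2$, and put $L=\log(1/\sigma)$ and $K=e^{(R+3)^2/4}$. If $K\sigma\le c_1$, then*
$$\int_{\Sigma(R)}\rho\big(|\nabla J|^2+|x^\perp|^2\big)\le CK\big(\sigma^2+\sigma\epsilon\sqrt L\big).$$

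*Proof.* We have $K\le e^{R_*}$, so $R+3\le2\sqrt{R_*}\le R_*-2$. Hence
$$\int_{\Sigma(R+3)}\big(|H|^2+|\nabla J|^2\big)\le CK\epsilon^2\le Cc_1 .$$
The Michael–Simon inequality [MS] states that $\|f\|_{L^2}\le C\int(|\nabla f|+|H||f|)$ for compactly supported $f$. If $c_1$ is small, the last term can be absorbed on $\Sigma(R+3)$. So Lemma 6 applies to each $\theta\in\{\theta_1,\theta_2\}$, with an absolute constant $C_0$ and with $d\le CK^{1/2}\epsilon$. Take $n=\lceil\log_2(1/\sigma)\rceil$.

By the coarea formula, choose a regular value $r_1\in(R,R+1)$ of $r$ such that
$$\int_{r=r_1}|\nabla\theta|\le\int_{\Sigma(R+1)}|\nabla\theta|\le CRd.$$
Define
$$S=\{s:\operatorname{dist}(s,Z)\le4C_0\sqrt n\,d\}\ \cup\ \theta(\{r=r_1\}).$$
This is a finite union of compact intervals, and $|S|\le CR^2\sqrt L\,d\le CK\epsilon\sqrt L$. By Lemma 5(iii),
$$\int_{\Sigma(R)\cap\{\theta\in S\}}\rho|\nabla\theta|^2\le C\sigma^2+CK\sigma\epsilon\sqrt L.\tag{5}$$

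Let $U=\Sigma(r_1)\cap\{\theta\notin S\}$. Lemma 6 gives $|U|\le CR^2\sigma^2$. If $s\notin S$ is a regular value of $\theta$, then $\{\theta=s\}$ misses $\{r=r_1\}$. Its part in $\Sigma(r_1)$ therefore consists of closed curves. Lemma 4(iii), Sard's theorem and the coarea formula give
$$\int_Uq|\nabla\theta|^2\le\int_U|H||\nabla\theta|.$$
Since $|H|\le|\phi|+r/2$, it follows that
$$\int_U|\nabla\theta|^2\le\Lambda^2\int_U|H|^2\le C\int_U|\phi|^2+CR^2|U|\le CK\sigma^2.\tag{6}$$
Adding (5) and (6) for $\theta_1$ and $\theta_2$ bounds the $\nabla J$ term. Lemma 4(i) then bounds the $x^\perp$ term. ∎

## 4. The Gaussian area is almost an integer

We compare a spherical slice of $\Sigma$ with great circles, as in White's treatment of two-dimensional minimizers [Wh1]. It is essential that the error is quadratic.

**Lemma 8.** *Let $\gamma$ be a closed unit-speed curve of length $l$ in $S^3$. Let $I$ be an orthogonal complex structure on $\mathbb R^4$, and put $\delta_\gamma=\int|\gamma'-I\gamma|^2$. Then*
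$$\operatorname{dist}(l,2\pi\mathbb Z)\le C(1+l)\delta_\gamma,\qquad|\gamma(s)-e^{sI}\gamma(0)|^2\le l\delta_\gamma\quad(0\le s\le l).$$

*Proof.* Put $y(s)=e^{-sI}\gamma(s)$. Then $|y'|=|\gamma'-I\gamma|$, which gives the second claim. Also $\langle y',Iy\rangle=-\frac12|y'|^2$ and $y(l)=e^{-lI}y(0)$. Hence
$$2(1-\cos l)=|y(l)-y(0)|^2\le l\delta_\gamma$$
and
$$|\sin l|=\Big|\int\langle y',Iy(0)\rangle\Big|\le\int\Big(\tfrac12|y'|^2+|y'|\,|y-y(0)|\Big)\le\big(\tfrac12+l\big)\delta_\gamma.$$
Together these prove the first claim. ∎

The next computation is a Gaussian variant of Simon's monotonicity identity [Si2]. Set
$$\eta=\int_{\Sigma(2)}\big(|\nabla J|^2+|x^\perp|^2\big),\qquad Q=4\int_{r>2}\zeta^2\rho\,\frac{|x^\perp|^2}{r^4}.$$

**Proposition 9.** *There is an integer $m$ with $|F-m-Q|\le C(\eta+\sigma\epsilon+\sigma^2)$.*

*Proof.* By the coarea formula, choose a regular value $r_0\in(1,2)$ of $r$ such that $\Gamma=\{r=r_0\}$ satisfies
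$$|\Gamma|\le C,\qquad\int_\Gamma\big(|\nabla J|^2+|x^\perp|^2\big)\le3\eta .$$
Orient each component $\gamma$ of $\Gamma$ by $X=jx^T/|x^T|$, and put $I=I_{J(p)}$ for some $p\in\gamma$. Along $\gamma$,
$$|X-Ix/r_0|\le2|x^\perp|+\int_\gamma|\nabla J|.$$
The components of $\Gamma/r_0\subset S^3$ therefore satisfy
$$\sum_\gamma\delta_\gamma\le C\eta.\tag{7}$$
By Lemma 8 and the inequality $0\le r_0-|x^T|\le|x^\perp|^2$ on $\Gamma$, there is an integer $m$ with
$$\frac1{2\pi r_0^2}\int_\Gamma|x^T|=m+O(\eta).\tag{8}$$

If a radial function $g$ solves $2g+rg'=\rho$, then
$$\operatorname{div}(gx^T)=\rho+g\langle H,x^\perp\rangle-\frac{g'}r|x^\perp|^2.$$
On $\Sigma(r_0)$ take $g=2(\rho(0)-\rho)/r^2$, which is a smooth function of $r^2$. The divergence theorem gives
$$\int_{\Sigma(r_0)}\rho=\frac{2(\rho(0)-\rho(r_0))}{r_0^2}\int_\Gamma|x^T|+O(\eta).\tag{9}$$
On $\{r>r_0\}$ take $g=-2\rho/r^2$. Then $g'/r=\rho/r^2+4\rho/r^4$, and the terms of order $r^{-2}$ combine into $\phi$:
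$$\operatorname{div}(gx^T)=\rho-\frac{2\rho}{r^2}\langle\phi,x^\perp\rangle-\frac{4\rho}{r^4}|x^\perp|^2 .$$
Multiply by $\zeta^2$, integrate, and use (4):
$$\int_{r>r_0}\rho=\frac{2\rho(r_0)}{r_0^2}\int_\Gamma|x^T|+Q+O(\eta+\sigma\epsilon+\sigma^2).\tag{10}$$
Add (9) and (10), and use (8) together with $\rho(0)=1/(4\pi)$. ∎

**Proof of Theorem 3.** Let $K$ and $L$ be as in Proposition 7, and note that $K^2R^4\le Ce^{R^2}$. If $K\sigma>c_1$, then $e^{R^2}\sigma^2\ge c$ and (1) is trivial.

Otherwise split the integral $Q$ at $r=R$. Propositions 7 and 9 give
$$\operatorname{dist}(F,\mathbb Z)\le CK\big(\sigma^2+\sigma\epsilon\sqrt L\big)+CR^{-4}\epsilon^2\le CK^2R^4\sigma^2L+CR^{-4}\epsilon^2 .$$
Lemma 5(ii) now gives (1). For small $\sigma$, the choice $R^2=L/2$ gives (2). For the remaining $\sigma$, (2) is trivial. ∎

**Sharpness of (2).** Consider a self-shrinking curve in $\mathbb C$ whose least distance from the origin is a small number $\varepsilon>0$. Its curvature is $p/2$, where $p=|z^\perp|=\varepsilon e^{(|z|^2-\varepsilon^2)/4}$. Since $p\le|z|$, we have $|z|^2\le C\log(1/\varepsilon)$. The arc between consecutive minima of $|z|$ has total curvature between $\pi$ and $\sqrt2\pi$ [AL]. Hence $\int p^2e^{-|z|^2/4}\ge c\varepsilon$ on this arc.

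Extend the arc by its two tangent rays, smooth the junctions slightly, and take the product with $\mathbb R\subset\mathbb C$. The result is a Lagrangian surface. It is tame uniformly in $\varepsilon$, because the curve has bounded total curvature.

For $R_*$ large we have $\sigma:=\|\phi\|\asymp\varepsilon$ and $\eta\le C\varepsilon^2$. Lemma 5(ii) gives $Q\le C\varepsilon$. Integrating over the strip where the $\mathbb R$-coordinate lies in $[2,3]$ gives $Q\ge c\varepsilon/\log^2(1/\varepsilon)$. The error in Proposition 9 is $O(\varepsilon^{3/2})$, so
$$\operatorname{dist}(F,\mathbb Z)\ge\frac{c\sigma}{\log^2(1/\sigma)}.$$
In particular, no bound $C\sigma^{1+\gamma}$ with $\gamma>0$ holds for tame surfaces.

## 5. Proofs of Theorems 1 and 2

Constants may now depend on the flow, and $\tau$ is always large.

### 5.1. Reduction to Euclidean space

We claim that, for the Euclidean metric in suitable coordinates, the surfaces $N_\tau\cap B_{\tau+2}$ are uniformly tame and their normal velocity $V$ satisfies
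$$\int_\tau^\infty\mathfrak e^2\,d\tau'\le Ce^{-\tau},\qquad\text{where }\mathfrak e=\|V\mp\phi\|.\tag{11}$$
The upper sign refers to Theorem 1 and the lower sign to Theorem 2. In Theorem 2 the claim is immediate, because $V=-\phi$. So consider Theorem 1.

*Tameness.* Huisken's monotonicity formula [H], applied after an isometric embedding of $M$, bounds the area ratios on $[0,T)$.

In case (S), the maximum principle gives $\cos\alpha\ge2\delta>0$ on $[0,T)$ [CL1, Wa]. Use normal coordinates $y$ in which the Kähler form equals $\omega_1$ at the origin. In a small ball the Euclidean Gauss map then satisfies $J_1\ge\delta$.

In case (L), the Lagrangian angle solves the heat equation, so it is bounded. Choose normal coordinates in which the Kähler form is $\omega_1+O(|y|^2)$ and the holomorphic volume form is $\omega_2+i\omega_3$ at the origin. Moser's argument gives a smooth coordinate change $y\mapsto y+O(|y|^3)$ after which the Kähler form is exactly $\omega_1$. This changes $\mu_\tau(f)$ by at most $C_Re^{-\tau}\|f\|_{C^1}$. The surfaces are now Lagrangian in $\mathbb C^2$. In a small ball their Euclidean phase is uniformly close to their phase in $M$, so it has a bounded real lift.

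*Velocity.* In both cases the metric is $g=g_{\rm Euc}+O(|y|^2)$, with Christoffel symbols $O(|y|)$. Modulo tangent vectors, the second fundamental form $A_g$ differs from the Euclidean one by the Christoffel term. Taking traces gives
$$|(H_g)^\perp-H|\le C\big(|y|^2|A_g|+|y|\big)$$
on $\Sigma_t$. Put $\kappa=e^{-\tau/2}$, so that $y=\kappa x$ and $dt=\kappa^2d\tau$. Then $|V-\phi|\le C(\kappa^3r^2|A_g|+\kappa^2r)$, and hence
$$\mathfrak e^2\le C\kappa^4\Big(1+\int_{\Sigma_t}|A_g|^2\Big).$$
The Gauss equation and the Gauss–Bonnet theorem give $\int_{\Sigma_t}|A_g|^2\le\int_{\Sigma_t}|H_g|^2+C$. Since $\int_0^T\int_{\Sigma_t}|H_g|^2\le|\Sigma_0|$, estimate (11) follows.

On $B_R$ the rescaled Euclidean and Riemannian area elements differ by a factor $1+O(R^2e^{-\tau})$. We may therefore use the Euclidean one.

### 5.2. Finite length

Let $\chi=\chi_0(r-\tau)$ be a cutoff equal to $1$ on $B_\tau$ and to $0$ outside $B_{\tau+1}$. Define
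$$\Phi=\int_{N_\tau}\chi^2\rho,\qquad\sigma^2=\|\chi\phi\|^2+\mathfrak e^2+e^{-\tau},\qquad D=\int_\tau^\infty\sigma^2,\qquad\ell=\int_\tau^\infty\sigma .$$
Then $\|\chi V\|\le2\sigma$. The first variation formula and the Gaussian tail bound give
$$\Phi'=-\int\chi^2\rho\langle\phi,V\rangle+O\big(e^{-2\tau}(1+\sigma)\big).$$
The error term is $O(e^{-\tau}\sigma^2)$. Consequently
$$|\Phi'|\le C\sigma^2,\qquad\pm\Phi'\le-\tfrac14\sigma^2+\mathfrak e^2+e^{-\tau}.$$
Since $\Phi$ is bounded, (11) shows that $D$ is finite and that $\Phi$ has a limit $m$. Moreover
$$|\Phi-m|\le CD,\qquad D\le4|\Phi-m|+Ce^{-\tau}.\tag{12}$$

Whenever $\sigma\le\frac12$, Theorem 3 applies to $N_\tau\cap B_\tau$, whose Gaussian area is $\Phi+O(e^{-4\tau})$. Since $\liminf\sigma=0$, the limit $m$ is an integer. Thus $|\Phi-m|=\operatorname{dist}(\Phi,\mathbb Z)$ for large $\tau$. Using $e^{-\tau}\le\sigma^2$, we conclude that whenever $\sigma\le\frac12$,
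$$D\le\frac{C\sigma}{\log^2(1/\sigma)},\qquad D\le C\Big(e^{R^2}\sigma^2\log\frac1\sigma+\frac{\sigma E}{R^4}\Big)\quad(R\ge2).\tag{13}$$

Put $u=\log(1/D)$. This is a locally bi-Lipschitz function of $\tau$ that tends to infinity, with $du/d\tau=\sigma^2/D$. We have
$$\sigma\ge cDu^2.\tag{14}$$
Indeed, this is clear if $\sigma\ge\sqrt D$. Otherwise $\log(1/\sigma)\ge u/2$, and it follows from (13). By (14),
$$\ell=\int_u^\infty\frac D\sigma\,du'\le\frac Cu,\qquad\Big(\frac1D\Big)'=\frac{\sigma^2}{D^2}\ge c.$$
Hence $D\le C/\tau$ and $\ell\le C/\log\tau$.

For $f\in C^1_c(B_R)$,
$$\Big|\frac d{d\tau}\int_{N_\tau}f\rho\Big|=\Big|\int_{N_\tau}\rho\,\big(df(V)-f\langle\phi,V\rangle\big)\Big|\le C\|f\|_{C^1}(\sigma+\sigma^2).$$
Applying this to $f/\rho$ shows that $\mu_\tau$ converges to a Radon measure $\mu$, with
$$|\mu_\tau(f)-\mu(f)|\le C_R\|f\|_{C^1}(\ell+D).\tag{15}$$

### 5.3. The limit is a union of planes

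Choose $\tau_k\to\infty$ with $\sigma(\tau_k)\to0$. By Lemma 5(ii), the local $L^2$ norms of $H$, $\nabla J$ and $x^\perp$ on $N_{\tau_k}$ tend to zero.

Consider the slices $\Gamma/r_0$ from Proposition 9. By (7) and Lemma 8, the components of length at most $\pi$ have total length tending to zero. The other components are bounded in number and subconverge to multiply covered great circles. So, along a subsequence, the length measures of the slices converge to $\nu=\sum m_j\mathcal H^1\llcorner(P_j\cap S^3)$, for finitely many planes $P_j$ and positive integers $m_j$.

Extend $f\in C^1(S^3)$ homogeneously of degree zero. Then
$$\operatorname{div}\frac{fx^T}{r^2}=\frac{f\langle H,x^\perp\rangle-df(x^\perp)}{r^2}+\frac{2f|x^\perp|^2}{r^4},$$
and this tends to zero in $L^1$ on every annulus. Hence $s^{-2}\int_{r=s}f|x^T|\to\nu(f)$, uniformly over regular values $s$ in compact subsets of $(0,\infty)$. For $h\in C_c((0,\infty))$, the coarea formula gives
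$$\int_{N_{\tau_k}}h(r)f\,\frac{|x^T|^2}{r^2}\longrightarrow\nu(f)\int_0^\infty h(s)\,s\,ds .$$
The left side also tends to $\mu(h(r)f)$, and the area bound gives $\mu(\{0\})=0$. Thus $\mu=\sum m_j\mathcal H^2\llcorner P_j$.

Finally, for $s<0$ the parabolic rescaling $\lambda\Sigma_{T+\lambda^{-2}s}$ equals $\sqrt{-s}\,N_\tau$ with $\tau=\log(\lambda^2/|s|)$. It therefore converges to $\mu$ as $\lambda\to\infty$. The same reasoning applies to blow-downs. This proves (a) in both theorems.

In the symplectic case we also have convergence as currents. By Allard's compactness theorem [A], every subsequential varifold limit of $N_{\tau_k}$ is integral, so it is determined by its weight $\mu$. On the compact set $\{J_1\ge\delta\}$ of oriented planes, the orientation is a continuous function of the unoriented plane. So the $P_j$ are symplectic, and $N_{\tau_k}\to\mathbf C:=\sum m_j[P_j]$ as currents. For each smooth compactly supported two-form $\xi$,
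$$\Big|\frac d{d\tau}\int_{N_\tau}\xi\Big|=\Big|\int_{N_\tau}\iota_Vd\xi\Big|\le C_\xi\sigma .$$
Since $\ell$ is finite, the whole family $N_\tau$ converges to $\mathbf C$.

### 5.4. Proof of (b)

By hypothesis, the oriented planes $P_j$ all have the same Gauss map $e\in S^2$. On $N_\tau\cap B_\tau$, with $R_*=\tau$, put
$$Y=\|J-e\|,\qquad W=\int_{N_\tau}\zeta^2\rho\,\omega_e .$$
The angle functions are Lipschitz functions of $J$, so $E\le CY$. By Section 5.3, $W\to m$. Since $1-J_e=\frac12|J-e|^2$,
$$\tfrac12Y^2=\Phi-W+O(e^{-4\tau}).$$

The form $\omega_J$ vanishes on a pair consisting of a normal and a tangent vector. Therefore
$$\big|\iota_V(d\rho\wedge\omega_e)|_{N_\tau}\big|\le C\rho|V|\big(|x^\perp|+r|J-e|\big).$$
Cartan's formula and Lemma 5(i),(ii) now give
$$|W'|\le C\sigma\big(\sigma+\epsilon+\|\zeta r(J-e)\|\big)\le C\sigma(\sigma+Y).$$
Together with (12), this yields $Y^2\le CD+C\int_\tau^\infty\sigma Y$. The function $Y$ is bounded. Taking the supremum over later times and absorbing, we obtain
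$$E\le CY\le C(\ell+\sqrt D).$$

Insert this in the second inequality of (13), and absorb the term $\sigma\sqrt D$ by Young's inequality. By (14), $\log(1/\sigma)\le Cu$. So for every $R\ge2$,
$$D\le C\big(e^{R^2}\sigma^2u+R^{-4}\sigma\ell\big).\tag{16}$$
This also holds trivially when $\sigma>\frac12$.

Put $h=\sqrt{Du}=\sqrt u\,e^{-u/2}$. One of the two terms on the right of (16) is at least $D/2$, so
$$-\frac{d\ell}{du}=\frac D\sigma\le C\big(e^{R^2/2}h+R^{-4}\ell\big).$$
Let $z=\log(\ell/h)$. Where $z\ge4$, choose $R^2=z$. For $u\ge3$ this gives
$$-\frac{d\log\ell}{du}\le\frac{C_1}{z^2},\qquad\frac{dz}{du}\ge\frac13-\frac{C_1}{z^2}.$$

Fix $z_0\ge4$ with $C_1/z_0^2\le\frac1{12}$. Suppose $z>z_0$ at some late time. Then $dz/du\ge\frac14$ from that time on, so $\int z^{-2}du<\infty$. Thus $\log\ell$ is bounded below, which contradicts $\ell\to0$.

Hence $\ell\le C\sqrt{Du}$. Now (16) with $R=2$ gives $D\le C\sigma^2u$, that is, $du/d\tau\ge c/u$. So $u\ge c\sqrt\tau$, and $\ell+D\le Ce^{-c'\sqrt\tau}$. By (15), this proves (b) in both theorems.

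### 5.5. Proof of (c)

We have $\int_0^T\int_{\Sigma_t}(|H_g|+|H_g|^2)<\infty$. So as $t\to T$, the surfaces $\Sigma_t$ converge both as measures and as currents. Let $\nu_s^\lambda$ and $\mathbf S_s^\lambda$, for $-1\le s\le0$, be the parabolically rescaled measures and currents. At $s=0$ these are the rescalings of the two limits.

For $f\in C_c^\infty(\mathbb R^4)$, working in the rescaled metric, we have
$$\frac d{ds}\nu^\lambda_s(f^2)\le-\frac12\int f^2|H|^2\,d\nu_s^\lambda+C_f,$$
where $C_f$ is independent of $\lambda$ by the area bound. This bounds $H$ locally in space-time $L^2$, uniformly in $\lambda$. It follows that, for each test two-form $\xi$,
$$\nu_0^\lambda(f^2)\le\nu_s^\lambda(f^2)+C_f|s|,\qquad|\mathbf S_0^\lambda(\xi)-\mathbf S_s^\lambda(\xi)|\le C_\xi\sqrt{|s|}.$$

Let $\lambda\to\infty$ and then $s\to0$. By Section 5.3, $\mathbf S_0^\lambda\to\mathbf C$, and every subsequential limit of $\nu_0^\lambda$ is at most $\mu$. On the other hand, $\nu_0^\lambda$ dominates the mass measure of $\mathbf S_0^\lambda$, and the mass measure of $\mathbf C$ is $\mu$. By lower semicontinuity of mass, every such limit is also at least $\mu$. Hence $\nu_0^\lambda\to\mu$. ∎

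## References

[A] W. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).

[AL] U. Abresch, J. Langer, The normalized curve shortening flow and homothetic solutions, J. Differential Geom. 23 (1986).

[CL1] J. Chen, J. Li, Mean curvature flow of surface in 4-manifolds, Adv. Math. 163 (2001).

[CL2] J. Chen, J. Li, Singularities of codimension two mean curvature flow of symplectic surfaces, arXiv:math/0208227.

[CM] T. Colding, W. Minicozzi, Uniqueness of blowups and Łojasiewicz inequalities, Ann. of Math. 182 (2015).

[CQZ] S.-C. Chang, H. Qiu, L. Zhang, Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow, arXiv:2612.01630.

[CS] O. Chodosh, F. Schulze, Uniqueness of asymptotically conical tangent flows, Duke Math. J. 170 (2021).

[FH] H. Fang, Y. Han, Uniqueness of tangent flows in mean curvature flow (I), (II), arXiv:2611.22105 and arXiv:2611.36928.

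[H] G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).

[K] K. Kurdyka, On gradients of functions definable in o-minimal structures, Ann. Inst. Fourier 48 (1998).

[LS] Y. Li, G. Székelyhidi, Singularity formations in Lagrangian mean curvature flow, arXiv:2410.22172.

[LSS] J. Lotay, F. Schulze, G. Székelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.

[LZ] T.-K. Lee, X. Zhao, Uniqueness of conical singularities for mean curvature flows, arXiv:2301.10883.

[Me] U. Menne, Weakly differentiable functions on varifolds, Indiana Univ. Math. J. 65 (2016).

[MS] J. Michael, L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$, Comm. Pure Appl. Math. 26 (1973).

[N] A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, Invent. Math. 168 (2007).

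[O] OpenAI, Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow, preprint (2026), github.com/openai/math.

[Sc] F. Schulze, Uniqueness of compact tangent flows in mean curvature flow, arXiv:1107.4643.

[Si1] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).

[Si2] L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. 1 (1993).

[T] N. Trudinger, On imbeddings into Orlicz spaces and some applications, J. Math. Mech. 17 (1967).

[Wa] M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, J. Differential Geom. 57 (2001).

[Wh1] B. White, Tangent cones to two-dimensional area-minimizing integral currents are unique, Duke Math. J. 50 (1983).

[Wh2] B. White, A local regularity theorem for mean curvature flow, Ann. of Math. 161 (2005).
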